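\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{que}[lem]{Question}
\newtheorem{prob}[lem]{Problem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cpb}{\overline{\mathbb{C}P^2}}
\newcommand{\wt}{\widetilde}
\newcommand{\Int}{\operatorname{int}}

\begin{document}
\title{Exotic 4-manifolds that no TQFT distinguishes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many smooth structures on one closed oriented 4-manifold on which every topological quantum field theory takes the same value.
No unitarity or semisimplicity is assumed, and the values still agree after passing to any finite cover.
Hence TQFTs do not classify smooth 4-manifolds, even within a homeomorphism type.
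We also show that TQFTs detect neither simple connectivity nor whether a 4-manifold is a blow-up.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{4-manifold and TQFT.}
Manifolds are smooth and oriented.
Homeomorphisms, diffeomorphisms and codimension $0$ embeddings preserve orientation unless we say otherwise.

A {\it TQFT} is a symmetric monoidal functor $Z$ from the oriented 4-dimensional bordism category to modules over a commutative ring \cite{At}.
It gives an invariant $Z(M)$ of closed 4-manifolds.
The axioms were modelled in part on Donaldson theory, so one would like to know how much of the smooth structure they can record.
The main known restriction is the following.

\begin{thm}[\cite{R}]
A semisimple TQFT, in particular a unitary one, takes equal values on homeomorphic closed 4-manifolds.
\end{thm}

The unitary case was first studied in \cite{FKNSWW}; see also \cite{KT} and \cite{RS}.
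Semisimplicity is used to cancel a summand $S^2\times S^2$.
In a general TQFT this summand may act nilpotently, and the argument gives nothing.
The following question is therefore left over.

\begin{que}\label{que}
Suppose that every TQFT takes the same value on two closed 4-manifolds. Are they diffeomorphic? Is this true at least when they are homeomorphic?
\end{que}

In higher dimensions the answer is no. Gripaios and Randal-Williams \cite{GR} showed that TQFTs miss certain exotic spheres, including Milnor's.
In dimension 3, Funar \cite{Fu} found distinct torus bundles with equal Turaev--Viro invariants.
In dimension 4 we know of no earlier pair, homeomorphic or not, on which all TQFTs were shown to agree.

\subsection{Invariant of finite rank.}
We need only a small part of the axioms.

\begin{defn}[Finite rank]\label{rank}
Let $I$ be a diffeomorphism invariant of closed connected 4-manifolds.
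We say that $I$ has finite rank if the following data exist for each connected sum $Y$ of copies of $S^1\times S^2$.
\begin{enumerate}
\item A finitely generated module $V$ over a commutative ring, with a linear action of $\pi_0\operatorname{Diff}^+(Y)$.
\item An element $v(N,\phi)\in V$ for each compact connected 4-manifold $N$ with a diffeomorphism $\phi:\partial N\to Y$. It depends only on the diffeomorphism class of $(N,\phi)$, and $v(N,f\circ\phi)=f\cdot v(N,\phi)$.
\end{enumerate}
We require that, for each compact connected $B$ with $\partial B=-Y$, the value $I(N\cup_\phi B)$ depends on $(N,\phi)$ only through $v(N,\phi)$.
\end{defn}

Every TQFT has finite rank, because $Z(Y)$ is dualizable and hence finitely generated.
The same holds for theories with values in super vector spaces.

\subsection{Aims.}
Our first aim is to answer both parts of Question~\ref{que} in the negative.
Our second aim is to exhibit cork twists which change a closed 4-manifold and change no invariant of finite rank.

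\subsection{Results.}
\begin{thm}\label{main}
There is an infinite family of closed connected 4-manifolds with the following properties.
\begin{enumerate}
\item Any two members are homeomorphic, and no two are diffeomorphic, even reversing orientation.
\item Every invariant of finite rank, in particular every TQFT, is constant on the family.
\item The homeomorphisms can be chosen so that {\rm(2)} also holds for each family of corresponding connected finite covers.
\end{enumerate}
\end{thm}

Each member has a summand $P$ which a TQFT takes for $S^2\times S^2$.

\begin{thm}\label{fake}
There is a closed connected 4-manifold $P$ with infinite fundamental group such that
$$I(N\#P)=I(N\#(S^2\times S^2))$$
for every closed connected 4-manifold $N$ and every invariant $I$ of finite rank.
The intersection form of the universal cover of $P$ is zero.
\end{thm}

The case $N=S^4$ shows that TQFTs do not detect simple connectivity.
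The last assertion is the reason why smooth structures can survive a connected sum with $P$: in the universal cover no stabilization takes place.

All our examples have infinite fundamental group.
We do not settle Question~\ref{que} for simply connected manifolds, and we do not claim that TQFTs miss every exotic pair.

\subsection{Cork twists and blow-ups.}
Let $C_{2,1}$ be the order $2$ Stein cork of Tange \cite{T}.

\begin{thm}\label{cork}
For each $r>0$ there is a closed 4-manifold containing $r$ disjoint copies of $C_{2,1}$ with the following property.
For ${\bf x}\in\{\ast,0\}^r$, let $M({\bf x})$ be the result of twisting the copies with $x_i=\ast$. Then
\begin{enumerate}
\item the largest number of disjoint embedded $(-1)$-spheres in $M({\bf x})$ is the number of $\ast$'s in ${\bf x}$;
\item $I(M({\bf x}))$ is independent of ${\bf x}$ for every invariant $I$ of finite rank.
\end{enumerate}
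\end{thm}

Thus a minimal 4-manifold can be homeomorphic to a blow-up and have all the same TQFT invariants.

\subsection{Sources of the method.}
Our argument parallels two features of the finite order corks in \cite[Lemma~3.2, Corollary~3.5]{T}.
First, a cyclic group acts there on the boundary, a subgroup extends to the interior, and the twist depends only on the quotient group.
We arrange a twist that factors in this way through a group with no nontrivial finite quotient. An invariant of finite rank cannot see such a twist.
Second, a symmetric array of corks is tested there by deleting copies until a Stein manifold remains.
We carry out a similar deletion on the infinite array of pieces in a universal cover.

Residual finiteness is also the mechanism in \cite{GR}, where it is applied to high-dimensional mapping class groups.
Using Davis's reflection construction to obtain closed exotic 4-manifolds, and erasing chambers in an infinite cover to distinguish them, is due to Davis, Hayden, Huang, Ruberman and Sunukjian \cite{DHHRS}; see also \cite{Ba}.
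The round handle argument in Lemma~\ref{stab} comes from \cite{BS}.
Distinguishing surgered nuclei by the growth of genus follows \cite{Y}.

\section{The 4-manifolds $P$, $Q_j$ and $Q({\bf x})$.}
\subsection{Extendability of handle slides.}
We begin with a form of Mal'cev's theorem on residual finiteness.

\begin{lem}\label{malcev}
Let a finitely generated group $F$ act linearly on a finitely generated module $V$ over a commutative ring.
Let $F_0$ be a normal subgroup such that $F/F_0$ has no nontrivial finite quotient.
Then every $v\in V$ fixed by $F_0$ is fixed by $F$.
\end{lem}
\begin{proof}
Choose finitely many generators of $V$, one of which is $v$.
Express the generators of $F$ and their inverses by matrices, and let $\Lambda$ be the subring generated by the entries.
The $\Lambda$-span $V_0$ of the chosen generators is $F$-invariant.

Since $\Lambda$ is a finitely generated ring, $V_0/\mathfrak m^nV_0$ is finite for every maximal ideal $\mathfrak m$ and every $n$.
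As $F_0$ is normal, it acts trivially on the $F$-orbit of the image of $v$ in this quotient.
The orbit is thus a finite transitive $F/F_0$-set, so it is a point.
Hence $wv-v\in\mathfrak m^nV_0$ for all $w\in F$ and all $\mathfrak m,n$.
By Krull's intersection theorem, $wv-v$ vanishes in the localization at every $\mathfrak m$. Therefore it is zero.
\end{proof}

\begin{prop}\label{slide}
Let $A$ be a closed connected spin 4-manifold such that $\pi_1(A)$ has no nontrivial finite quotient, and let $g\in\pi_1(A)$.
Let $A_g$ be the result of surgery on a circle representing $g$, framed so that the spin structure extends over the trace.
Then
$$I(N\#A_g)=I(N\#A\#(S^2\times S^2))$$
for every closed connected $N$ and every $I$ of finite rank.
\end{prop}
\begin{proof}
Let $A^\circ$ be $A$ minus the ball used for the connected sum.
Let $B=\natural^{k+1}S^1\times B^3$, with $\pi_1(B)$ free on $y_1,\dots,y_k,t$.
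Choose an embedding $\iota:B\to\Int A^\circ$ which sends the $y_i$ to generators of $\pi_1(A)$ and sends $t$ to $1$.
Give $B$ the induced spin structure.
Put $F=\langle y_1,\dots,y_k\rangle$, and let $F_0$ be the kernel of $F\to\pi_1(A)$.

Sliding the handle $t$ over the handle $y_i$ gives a diffeomorphism $\sigma_i$ of $B$.
It fixes a small interior ball $B_0$ about the base point, fixes all $y_l\in\pi_1(B)$, and sends $t$ to $ty_i$.
Rotating a 1-handle $[0,1]\times B^3$ by the essential loop in $SO(3)$ acts trivially on $\pi_1(B)$ and changes the spin structure along that handle only.
After composing with such rotations, we may assume that each $\sigma_i$ preserves the spin structure.
Since $F$ is free, $y_i\mapsto\sigma_i$ defines an action $w\mapsto\sigma_w$ of $F$ on $B$. On $\pi_1(B)$ we have $\sigma_w(t)=tw$.

Suppose that $w\in F_0$. We claim that $\iota$ and $\iota\sigma_w$ are isotopic in $\Int A^\circ$.
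Regard $B$ as a regular neighborhood of the union of $B_0$ and $k+1$ arcs.
The two embeddings agree on $B_0$ and on $\pi_1(B)$.
So the images of the arcs are homotopic rel endpoints outside $\iota(\Int B_0)$, and by general position they are isotopic.
The two normal framings of each arc differ by an element of $\pi_1(SO(3))$.
This element is trivial, because the two embeddings induce the same spin structure.
Shrinking $B$ into a thin neighborhood of $B_0$ and the arcs proves the claim.

Put $E=(N\#A)-\iota(\Int B)$, $Y=-\partial B$ and $\phi=\iota^{-1}:\partial E\to Y$.
By the claim and isotopy extension, $\phi^{-1}\sigma_w\phi$ extends to a diffeomorphism of $E$ for every $w\in F_0$.
Thus $F_0$ fixes $v(E,\phi)$, and by Lemma~\ref{malcev} so does $F$.

Let $B'$ be obtained from $B$ by surgery on an interior circle $\ell$ representing $t$, framed so that the spin structure extends over the trace.
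We have shown that $I(E\cup_{\sigma_w^{-1}\phi}B')$ is independent of $w\in F$.
This manifold is the result of surgery on $N\#A$ along $\iota\sigma_w(\ell)$.
That circle represents the image of $w$ in $\pi_1(A)$, and the spin structure of $A$ extends over the trace.
For $w=1$ we obtain $N\#A\#(S^2\times S^2)$. For $w$ mapping to $g$ we obtain $N\#A_g$.
\end{proof}

\subsection{Construction of $P$.}
Consider Higman's group
$$H=\langle a,b,c,d\mid a^{-1}ba=b^2,\ b^{-1}cb=c^2,\ c^{-1}dc=d^2,\ d^{-1}ad=a^2\rangle .$$
It has no nontrivial finite quotient, and $a$ has infinite order \cite{H}.
The 2-complex $\mathcal H$ of this presentation is aspherical \cite{DV}.
Let $L_H$ be a spin 5-dimensional handlebody with one 0-handle, four 1-handles and four 2-handles realizing the presentation, and put $\Sigma=\partial L_H$.

For a connected 5-dimensional handlebody with handles of index at most $2$, the boundary is connected and has the same fundamental group, since the dual handles have index at least $3$.
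Thus $\pi_1(\Sigma\#\Sigma)=H*H'$, where a prime marks the second copy.

\begin{defn}[$P$]
We put $P=(\Sigma\#\Sigma)_g$ with $g=a^{-1}a'$.
\end{defn}

The group $\pi_1(P)$ is the amalgam of $H$ and $H'$ over $a=a'$.
It is infinite and has no nontrivial finite quotient.
We write $\wt X$ for the universal cover of $X$.

\begin{defn}[Deletable]
A 4-manifold without boundary is deletable if each compact subset has a neighborhood which embeds in a closed connected 4-manifold with $b^+=0$.
\end{defn}

For example, $\cpb$ is deletable.

\begin{lem}\label{Pdel}
Each compact subset of $\wt P$ has a neighborhood which embeds in a closed connected 4-manifold with $b_2=0$.
In particular, $\wt P$ is deletable and its intersection form is zero.
\end{lem}
\begin{proof}
We have $P=\partial L$, where $L$ is $L_H\natural L_H$ with one more 2-handle.
The spine of $L$ is $\mathcal H\vee\mathcal H'$ with a 2-cell attached along $a^{-1}a'$.
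This is homotopy equivalent to the union of $\mathcal H$ and $\mathcal H'$ along the circle $a=a'$, which is $\pi_1$-injective on both sides.
Hence $L$ is aspherical.
So $\wt L$ is contractible, and the boundary map on its 2-handles is injective. Also $\partial\wt L=\wt P$.

Given a compact subset of $\wt P$, choose a finite connected subhandlebody $L'\subset\wt L$ containing a neighborhood of it in $\wt L$.
Then $\partial L'$ contains a neighborhood of it in $\wt P$.
By the injectivity just noted, $H_2(L';\Q)=0$. The exact sequence
$$H^2(L';\Q)\cong H_3(L',\partial L';\Q)\to H_2(\partial L';\Q)\to H_2(L';\Q)$$
gives $b_2(\partial L')=0$.
\end{proof}

\subsection{Deleting pieces of a universal cover.}
Let $M=Q\#N_1\#\cdots\#N_k$ be a connected sum of closed connected 4-manifolds, formed at disjoint balls in $Q$.
Assume that every $\wt N_i$ is deletable.
The cover $\wt M$ is assembled from copies of $\wt Q$ and of the $\wt N_i$.
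One removes the lifts of the balls used for the sums, which we call {\it gluing balls}, and identifies their boundaries in the pattern of a tree.
From now on a {\it surface} is closed, connected, oriented and smoothly embedded.

\begin{lem}\label{delete}
Let $S\subset\wt M$ be a surface meeting at least one copy of $\wt Q$.
In each copy of $\wt Q$ that it meets, choose an open set containing the part of $S$ in that copy and all gluing balls whose boundaries meet $S$.
Suppose that the disjoint union $U$ of these open sets is embedded in a closed connected 4-manifold $X$.

Then there are a closed connected 4-manifold $R$ with $b_1(R)=b^+(R)=0$ and a surface $S'\subset X\#R$ with the same genus and self-intersection as $S$.
Moreover $[S']\cdot[G]=[S]\cdot[G]$ for every surface $G\subset U$ missing the gluing balls, where on the left $[G]\in H_2(X)$.
\end{lem}
\begin{proof}
The surface $S$ meets only finitely many pieces.
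In each copy of an $\wt N_i$ that it meets, take the part of $S$ in that copy together with the gluing balls whose boundaries meet $S$.
Embed a neighborhood of this compact set in a closed connected manifold with $b^+=0$.

Take the disjoint union of $X$ and these closed manifolds.
Remove the gluing balls whose boundaries meet $S$, and identify those boundaries as in $\wt M$.
The result contains a neighborhood of $S$, and there $S$ meets each $G$ just as it does in $\wt M$.
The result is connected, so it has the form $X\#R_0$, where $R_0$ is a connected sum of the chosen closed manifolds and copies of $S^1\times S^3$.
Hence $b^+(R_0)=0$.

Finally, perform surgery on circles in the summand $R_0$ representing a basis of $H_1(R_0;\Q)$.
By general position they can be taken disjoint from $S$.
Each surgery lowers $b_1$ by $1$, raises the Euler characteristic by $2$ and preserves the signature. It therefore preserves $b^+$.
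The intersection numbers of $S$ with classes from $X$ are unchanged.
\end{proof}

\subsection{Reflection manifolds.}\label{refl}
We recall Davis's construction \cite{Da}, in the form given in \cite[Section~3]{DHHRS}.
Let $C$ be a compact connected 4-manifold with nonempty connected boundary.
A smooth flag triangulation of $\partial C$ with $p$ vertices determines a right-angled Coxeter group.
Reflecting $C$ in the dual 3-cells produces a smooth manifold $D$ with a locally finite tiling by {\it chambers}.
The commutator subgroup acts freely on $D$.
The quotient is a closed oriented manifold with $2^{p-1}$ chambers $C$ and $2^{p-1}$ chambers $-C$.
The chambers of $D$ can be ordered so that each one after the first meets the union of its predecessors in a PL 3-ball in the boundary.

In any chamber of the quotient, we may keep a collar of the boundary and replace the rest by another connected manifold with the same oriented boundary.
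If all resulting chambers are simply connected, we call the resulting closed manifold $Q$ a {\it reflection manifold}.
The replacements lift to $D$ and do not affect how the chambers meet.
So the union $D_n$ of the first $n$ chambers is PL homeomorphic to their boundary connected sum, and the modified $D$ is $\wt Q$.
Since PL homeomorphic smooth 4-manifolds are diffeomorphic, we have the following.

\begin{lem}\label{chambers}
Every compact subset of $\wt Q$ lies in some $\Int D_n$.
This open set is diffeomorphic to the interior of the boundary connected sum of its chambers.\qed
\end{lem}

Connected sums with $Q$ will always be formed at balls inside the collars.

\subsection{Construction of $Q_j$.}
Let $K$ be the nucleus of the $K3$ surface \cite{G2}.
It is obtained from $B^4$ by attaching 2-handles along a $0$-framed right-handed trefoil and a $(-2)$-framed meridian.
It is a simply connected Stein domain with even unimodular intersection form.
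It contains a torus $T$ of square $0$, a regular fiber in a cusp neighborhood, and a sphere meeting $T$ once.
The complement $K'$ of $K$ in the $K3$ surface is the Milnor fiber of $x^2+y^3+z^{11}$.
This is also a simply connected Stein domain, and $\partial K'=\partial(-K)$. See \cite{GS} for these facts.

Apply Section~\ref{refl} to $C=K$, and replace every chamber $-K$ by $K'$.
We obtain a reflection manifold $Q_0$ all of whose chambers are Stein with the orientation induced from $Q_0$.

Every Alexander polynomial is realized by a knot of unknotting number one \cite{Ko}.
For $j\ge1$, choose such a knot $J_j$ whose symmetrized Alexander polynomial $\Delta_j$ has top degree $j$.
Let $K_j$ be the result of knot surgery \cite{FS} on $K$ along $T$ using $J_j$.
That is, $T\times D^2$ is replaced by the product of $S^1$ and the exterior of $J_j$, with the longitude matched to $\partial D^2$.
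A parallel copy of $T$ survives in $K_j$, and we denote it again by $T$.

\begin{defn}[$Q_j$]
Let $Q_j$ be obtained from $Q_0$ by replacing one fixed chamber $K$ by $K_j$.
\end{defn}

\begin{lem}\label{stab}
The manifolds $K_j$ and $K$ are homeomorphic rel boundary.
They become diffeomorphic rel boundary after a connected sum with $\cpb\#(S^2\times S^2)$.
\end{lem}
\begin{proof}
The complement of $T$ in $K$ is simply connected, so $K_j$ is simply connected.
Knot surgery preserves the intersection form, and the boundary is a homology sphere.
The first assertion follows from \cite{F} and \cite{Bo}.

Write $T\times D^2$ as the product of $S^1$ and the exterior of the unknot.
A $\pm1$-surgery on a crossing circle turns this exterior into that of $J_j$, preserving the meridian and the longitude.
So there is a cobordism from $K$ to $K_j$, trivial along the boundary, obtained by attaching the product of $S^1$ and a 4-dimensional 2-handle.
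Dividing $S^1$ into two arcs divides this product into a 5-dimensional 2-handle and a 3-handle.

The middle level is obtained from each end by surgery on one circle.
Both ends are simply connected, so $K\#\xi\cong K_j\#\xi'$ rel boundary for some $S^2$-bundles $\xi,\xi'$ over $S^2$.
The two such bundles become diffeomorphic after a sum with $\cpb$.
\end{proof}

\subsection{Construction of $Q({\bf x})$.}\label{Qx}
We use the case $n=2$, $m=1$ of \cite[Proposition~1.7]{T}.
It gives a simply connected Stein domain $W$ with intersection form $\langle-1\rangle$ which contains $C_{2,1}$, such that the cork twist $W^\ast$ of $W$ is a blow-up $C\#\cpb$.
Here $C$ is contractible and $\partial C=\partial W$.

Apply Section~\ref{refl} to $C$, using a triangulation with $2^{p-1}\ge r$, and select $r$ chambers oriented as $C$.

\begin{defn}[$Q({\bf x})$]
For ${\bf x}\in\{\ast,0\}^r$, let $Q({\bf x})$ be obtained by replacing the $i$-th selected chamber by $W$ if $x_i=0$, and by $W^\ast$ if $x_i=\ast$.
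\end{defn}

These manifolds differ by twists on $r$ disjoint corks, so they are homeomorphic \cite{F}.

\section{Proofs of main results}
\subsection{The invariants of $P$.}
\begin{proof}[\bf Proof of Theorem~\ref{fake}]
We first identify $\Sigma_a$.
It bounds the spin handlebody obtained from $L_H$ by adding a 2-handle along $a$.
Homotopic attaching circles in a 4-manifold are isotopic, so we may cancel handles as the presentation indicates.
The new 2-handle cancels $a$.
The first relation then becomes $b=1$ and cancels $b$.
In the same way the second cancels $c$ and the third cancels $d$.
What remains is a spin handlebody with one 0-handle and one 2-handle, namely $S^2\times B^3$.
Hence $\Sigma_a=S^2\times S^2$.

Apply Proposition~\ref{slide} once with $A=\Sigma\#\Sigma$, and then twice with $A=\Sigma$ and $g=a$:
\begin{align*}
I(N\#P)&=I(N\#\Sigma\#\Sigma\#(S^2\times S^2))\\
&=I(N\#\Sigma\#(S^2\times S^2))=I(N\#(S^2\times S^2)).
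\end{align*}
We have seen that $\pi_1(P)$ is infinite. The assertion about $\wt P$ is in Lemma~\ref{Pdel}.
\end{proof}

\subsection{Surfaces in the universal cover.}
We use the following facts on Seiberg--Witten invariants.
Here $X$ is closed and connected with $b^+(X)>1$.
We identify homology with cohomology and work modulo torsion.

\begin{enumerate}
\item[(S1)] If $X$ is symplectic, then $SW_X\ne0$.
If $X$ is a minimal surface of general type, then its basic classes are $\pm c_1(X)$, it has simple type, and $c_1(X)^2>0$. See \cite{GS}.
\item[(S2)] If $S\subset X$ is a surface of genus $g\ge1$ with $[S]^2\ge0$, then $|\kappa\cdot[S]|\le 2g-2$ for every basic class $\kappa$. See \cite{GS}.
\item[(S3)] Let $R$ be closed and connected with $b_1(R)=b^+(R)=0$.
Its intersection form has an orthogonal basis $e_1,\dots,e_l$ with $e_i^2=-1$ \cite{Do}.
For each basic class $\kappa$ of $X$, the classes $\kappa\pm e_1\pm\cdots\pm e_l$ are basic for $X\#R$.
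If $X$ has simple type, there are no others. See \cite{KMT} and \cite[Theorem~14.1.1]{Fr}.
\item[(S4)] Let $X$ be simply connected and contain $K$.
Replacing $K$ by $K_j$ gives a simply connected manifold whose invariant is $SW_X\cdot\Delta_j(\exp(2[T]))$ in the group ring $\Z[H_2(X)]$ \cite{FS}.
\end{enumerate}

For $j\ge0$ we put
$$M_j=Q_j\#\cpb\#P .$$

\begin{lem}\label{genus}
Let $j\ge1$, and let $S\subset\wt M_j$ be a surface of genus at most $j$ with $[S]^2\ge0$.
Then $S$ has intersection number zero with every lift of $T\subset K_j$.
\end{lem}
\begin{proof}
We may assume that $S$ meets a copy of $\wt Q_j$.
After adding trivial handles, we may also assume that its genus is $j$.
By Lemma~\ref{chambers}, we can take the set $U$ of Lemma~\ref{delete} to be a finite disjoint union of sets $\Int D_n$.
Let $T_1,\dots,T_s$ be the lifts of $T$ in $U$. All other lifts are disjoint from $S$.

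Undo the $s$ knot surgeries in $U$.
The result embeds in a boundary connected sum of copies of $K$ and $K'$, and we may include at least two copies of $K$.
This sum is a simply connected Stein domain with $b^+>1$.
Its contact boundary has a simply connected symplectic cap \cite{EMM}.
Thus it embeds in a closed simply connected symplectic manifold $X_0$ with $b^+>1$.
Redoing the knot surgeries embeds $U$ in a closed manifold $X$.
By (S4) and (S1),
$$SW_X=SW_{X_0}\prod_{i=1}^s\Delta_j(\exp(2[T_i])),\qquad SW_{X_0}\ne0 .$$

Let $S'\subset X\#R$ be given by Lemma~\ref{delete}.
Define the {\it width} of a nonzero element of $\Z[H_2(X)]$ to be the maximum minus the minimum of $\kappa\cdot[S']$ as $\kappa$ runs over its support.
The group ring is an integral domain, so width is additive under products.
Hence the width of $SW_X$ is at least $4j\sum_i|[T_i]\cdot[S]|$.

On the other hand, (S3) and (S2) give
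$$|(\kappa+e_1+\cdots+e_l)\cdot[S']|\le2j-2$$
for every basic class $\kappa$ of $X$.
So the width of $SW_X$ is at most $4j-4$.
It follows that $[T_i]\cdot[S]=0$ for all $i$.
\end{proof}

\subsection{Exotic 4-manifolds $M_j$.}
\begin{proof}[\bf Proof of Theorem~\ref{main}]
By Lemma~\ref{stab}, there is a homeomorphism $M_0\to M_j$ which is the identity outside $K$.
By Theorem~\ref{fake} and Lemma~\ref{stab},
$$I(M_j)=I(Q_j\#\cpb\#(S^2\times S^2))=I(Q_0\#\cpb\#(S^2\times S^2))=I(M_0)$$
for every $I$ of finite rank. This proves (2).

Since $\pi_1(P)$ has no nontrivial finite quotient, a connected $d$-fold cover of $M_0$ is trivial over the summand $P$.
It therefore has the form $\widehat Q\#d\,\cpb\#dP$, where $\widehat Q$ is a connected cover of $Q_0$.
The corresponding cover of $M_j$ is obtained by replacing $d$ disjoint copies of $K$ by $K_j$.
Applying Theorem~\ref{fake} and Lemma~\ref{stab} $d$ times each proves (3).

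It remains to distinguish the smooth structures.
For a closed connected 4-manifold $M$, let $V_g(M)\subset H_2(M;\Q)$ be the subspace spanned by the images of the surfaces in $\wt M$ of genus at most $g$ and nonnegative square.
These subspaces increase with $g$, so they are eventually equal to some $V_\infty(M)$.
Let $\gamma(M)$ be the least $g$ with $V_g(M)=V_\infty(M)$.
This integer is a diffeomorphism invariant.

The intersection number of $[T]$ with the image of a surface $S\subset\wt M_j$ is the sum of the intersection numbers of $S$ with the lifts of $T$.
By Lemma~\ref{genus}, $V_j(M_j)$ is therefore orthogonal to $[T]$.

However, $H_2(K_j)$ contains a class $\beta$ with $\beta\cdot[T]=1$.
After adding a multiple of $[T]$, we may assume that $\beta^2\ge0$.
A surface in $K_j$ representing $\beta$ lifts to $\wt M_j$, because $K_j$ is simply connected.
So $V_\infty(M_j)$ is not orthogonal to $[T]$, and $\gamma(M_j)>j$.

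Thus the $M_j$ represent infinitely many oriented diffeomorphism types.
At most two of these give the same unoriented type, so an infinite subfamily satisfies (1).
\end{proof}

\section{Cork twists which change minimality.}
In this section, much as in \cite{T}, we delete every copy of the cork but one.
We keep the notation of Section~\ref{Qx}.

\begin{lem}\label{sphere}
Let $X$ be a minimal surface of general type with $b^+>1$, and let $R$ be as in {\rm(S3)}.
Then every embedded $(-1)$-sphere $S\subset X\#R$ is orthogonal to $H_2(X)$.
\end{lem}
\begin{proof}
Modulo torsion, write $[S]=\alpha+\beta$ with $\alpha\in H_2(X)$ and $\beta\in H_2(R)$. Suppose that $\alpha\ne0$.
The reflection $\kappa\mapsto\kappa+2(\kappa\cdot[S])[S]$ is induced by a diffeomorphism, so it preserves the set of basic classes.

Take $\kappa=c_1(X)\pm e_1\pm\cdots\pm e_l$. The number $\kappa\cdot[S]$ is odd.
By (S1) and (S3), the class $c_1(X)+2(\kappa\cdot[S])\alpha$ equals $\pm c_1(X)$.
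Hence $(\kappa\cdot[S])\alpha=-c_1(X)$.
So $\kappa\cdot[S]$ does not depend on the signs in $\kappa$, which forces $\beta=0$.
But then $[S]^2=\alpha^2>0$, a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{cork}]
Homeomorphic closed oriented 4-manifolds become diffeomorphic after sufficiently many sums with $S^2\times S^2$ \cite{G1}.
Choose $k$ so that the manifolds $Q({\bf x})\#k(S^2\times S^2)$ are all diffeomorphic, and put
$$M({\bf x})=Q({\bf x})\#kP .$$
Theorem~\ref{fake} gives (2).

Let $s$ be the number of $\ast$'s in ${\bf x}$.
The chambers $W^\ast$ contain $s$ disjoint $(-1)$-spheres. We show that there cannot be more.

Lift an arbitrary $(-1)$-sphere to a sphere $S$ in the universal cover.
Let $W_0$ be a lift of an untwisted chamber $W$.
We claim that $S$ is orthogonal to $H_2(W_0)$.
We may assume that $S$ meets $W_0$.
Take the set $U$ of Lemma~\ref{delete} to be a disjoint union of sets $\Int D_n$, with $W_0$ among their chambers.

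Each chamber is one of $W,W^\ast,C,-C$.
Capping it with $-C$, or with $C$ in the last case, gives a closed simply connected manifold with $b^+=0$.
We do this to every chamber of $U$ except $W_0$.
Every Stein domain embeds in a minimal surface of general type \cite{LM}.
Applying this to $W_0\natural K\natural K$, we embed $W_0$ in such a surface $X$ with $b^+>1$.
By Lemma~\ref{chambers}, $U$ then embeds in the connected sum of $X$ and the capped chambers, with $H_2(W_0)$ mapping into $H_2(X)$.
Lemmas~\ref{delete} and~\ref{sphere} now prove the claim.

By Mayer--Vietoris, the second homology of the universal cover is the orthogonal sum of the second homology groups of the chambers and of the copies of $\wt P$.
By the claim, $[S]$ has no component in any lift of $W$.
Hence every $(-1)$-sphere in $M({\bf x})$ has its class in $E_1\oplus E_2$.
Here $E_1\cong\Z^s$ comes from the chambers $W^\ast$, and $E_2$ is the sum of the images of $H_2(\wt P)$ in the $k$ summands $P$.

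The subgroup $E_2$ is orthogonal to $E_1$, and by Lemma~\ref{Pdel} it is orthogonal to itself.
So the intersection form on $E_1\oplus E_2$ has rank $s$.
It admits at most $s$ pairwise orthogonal classes of square $-1$, which proves (1).
\end{proof}

\section{Problems}
Our argument depends on the failure of residual finiteness, and our examples are connected sums. This suggests two problems.

\begin{prob}
Answer Question~\ref{que} for 4-manifolds with residually finite fundamental group, in particular for simply connected ones.
\end{prob}

\begin{prob}
Decide whether there is an exotic pair of closed aspherical 4-manifolds on which all TQFTs agree.
\end{prob}

\end{document}
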